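\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib}
\usepackage[margin=1in]{geometry}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\bdiag}{\mathrm{blockdiag}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\Bing}{\mathrm{Bing}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\title{Exact simulation from the real matrix Bingham distribution in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The matrix Bingham distribution is the basic exponential family for a $k$-dimensional subspace of $\R^p$. It arises as a posterior distribution in factor analysis and as the exponential mechanism for private principal components. Polynomial-time samplers are available when $k=1$, and for the complex analogue, but to our knowledge none has been found for real subspaces of growing dimension. Here an algorithm is constructed that returns an exact draw, for every $k$ and every parameter matrix. Its expected number of real-arithmetic operations is polynomial in $p$ and in the logarithm of the range of the parameter's eigenvalues. The construction views a random projection matrix as the shared variation matrix of a factor model, whose loadings have a matrix-$t$ distribution with negative degrees of freedom. This leads to a deterministic polynomial-time algorithm for the series of the confluent hypergeometric function of a real matrix argument, which is then used to drive an exact sampler. Applications are given to Bayesian factor models and to differential privacy.
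\end{abstract}

\noindent\textbf{\textit{Keywords---}} Directional statistics; Latent factor models; Matrix-$t$ distribution; Pfaffian; Stochastic localisation; Zonal polynomials.

\section{Introduction}

Many multivariate methods summarise data by choosing a subspace. Identify a $k$-dimensional subspace of $\R^p$, where $1\le k<p$, with its orthogonal projection matrix $P$. Given a real symmetric $p\times p$ matrix $A$, the \emph{matrix Bingham distribution}, written $\Bing_{p,k}(A)$, has density
\begin{equation}\label{eq:bingham}
Z(A)^{-1}\exp\{\tr(AP)\}
\end{equation}
with respect to the uniform distribution on such matrices. Equivalently, $P=UU^\T$, where the $p\times k$ matrix $U$ has orthonormal columns and density proportional to $\exp\{\tr(U^\T AU)\}$. Denote the eigenvalues of $A$ by $\lambda_1\ge\cdots\ge\lambda_p$. We call $s(A)=\lambda_1-\lambda_p$ the \emph{spread} and $g(A)=\lambda_k-\lambda_{k+1}$ the \emph{gap}. The problem addressed in this paper is whether one can simulate from~\eqref{eq:bingham} in polynomial time when $k$ is allowed to grow with $p$.

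The distribution was introduced for axial data \citep{Bin74} and later extended to frames and subspaces \citep{KM77,Chi03}. It has since found uses in Bayesian models for covariance matrices and networks \citep{Hof09}, and in private data analysis \citep{CSS13}. Practitioners generally rely on the Gibbs sampler of \citet{Hof09}, on Hamiltonian Monte Carlo over an unconstrained matrix \citep{JHD21}, or on the rejection sampler of \citet{KGM18}. We know of no running-time guarantee for these methods that is polynomial in $k$.

Guarantees do exist in neighbouring cases. For $k=1$, \citet{KT13} gave a polynomial-time method, and \citet{GLLR21} gave an exact sampler whose expected cost is polynomial in $p$ and $s(A)$. For fixed $k$, \citet{YD25} study a sampler that becomes accurate as $p\to\infty$. The closest result for general rank is that of \citet{LMV21}, who sample approximately, in polynomial time, from the \emph{complex} analogue of~\eqref{eq:bingham} and from more general unitary orbits. They reduce the problem to a log-concave density on a Gelfand--Tsetlin polytope. For real matrices, the corresponding density has inverse square-root singularities and is not log-concave, so their argument does not apply.

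A parallel difficulty concerns the normalising constant $Z(A)$, which is a hypergeometric function of matrix argument. The standard algorithm of \citet{KE06} sums over integer partitions, whose number is superpolynomial in the truncation degree when the rank grows. The holonomic method of \citet{HNTT13} uses a differential system of rank $2^p$. Laplace and saddlepoint methods \citep{BW02,KPW13} are fast, but their error cannot be made arbitrarily small.

Our approach resembles one that \citet{HJ22} use to construct priors for factor models. They leave the loadings matrix $\Lambda$ unconstrained, give it a matrix normal or matrix-$t$ distribution, and reason through the moments of the \emph{shared variation matrix} $\Delta=\Lambda\Lambda^\T$. We show that such moments also bear on the two computational problems above. The moments of a uniform projection matrix are those of $-\Delta$ under a matrix-$t$ distribution, continued to negative degrees of freedom. At positive degrees of freedom these moments are given by a Pfaffian, and the continuation is polynomial interpolation. Thus $Z(A)$ can be evaluated to any precision (Theorem~\ref{thm:constant}). Combining such evaluations with three rejection schemes gives our main result, an exact sampler whose expected cost is polynomial in $p$ and $\log\{2+s(A)\}$, uniformly in $k$ (Theorem~\ref{thm:main}).

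Section~\ref{sec:param} describes a parameterisation of~\eqref{eq:bingham} and our model of computation. The normalising constant is treated in Section~\ref{sec:constant} and the sampler in Section~\ref{sec:simulation}, while Section~\ref{sec:applications} contains two applications. All proofs are collected in the Supplementary Materials, which follow the discussion.

\section{Parameterisation of the matrix Bingham distribution}\label{sec:param}

Write $\|\cdot\|$ for the operator norm, $\|\cdot\|_F$ for the Frobenius norm and $\Gamma_k$ for the multivariate gamma function. Let $U$ be uniform on the $N\times k$ matrices with orthonormal columns, and let $q+k\le N$. Then the matrix $M$ formed by any $q$ fixed rows of $U$ has density
\begin{equation}\label{eq:block}
f_{N,q}(M)=b_{N,q}\det(I_k-M^\T M)^{(N-q-k-1)/2},\qquad
b_{N,q}=\frac{\Gamma_k(N/2)}{\pi^{qk/2}\,\Gamma_k\{(N-q)/2\}},
\end{equation}
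on the set $\|M\|<1$ \citep[][Chapter 7]{Eat89}. We abbreviate $f=f_{p,p-k}$, $b=b_{p,p-k}$ and $d=k(p-k)$.

Adding a multiple of the identity to $A$ does not change~\eqref{eq:bingham}. After a rotation we may also take $A=\diag(\lambda_1,\ldots,\lambda_p)$. The density is proportional to $e^{-\EE(P)}$, where
\[
\EE(P)=\lambda_1+\cdots+\lambda_k-\tr(AP)\ge0
\]
will be called the \emph{shortfall}. For a matrix $M=(M_{ji})$ with rows $j=k+1,\ldots,p$, columns $i=1,\ldots,k$ and $\|M\|<1$, define
\[
U(M)=\begin{pmatrix}(I_k-M^\T M)^{1/2}\\ M\end{pmatrix},\qquad P(M)=U(M)U(M)^\T .
\]

\begin{proposition}\label{prop:chart}
If $M$ has density $f$, then $P(M)$ is uniform. With $w_{ji}=\lambda_i-\lambda_j$,
\begin{equation}\label{eq:quadratic}
\EE\{P(M)\}=\sum_{i\le k<j}w_{ji}M_{ji}^2 .
\end{equation}
Moreover, $b\ge\pi^{-d}$, and the mean shortfall under $\Bing_{p,k}(A)$ is at most $(d/2)\log[\pi\{s(A)+d\}]+\log2$.
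\end{proposition}

The proposition locates the difficulty. In these coordinates the target is a normal density on a convex set, multiplied by $\det(I_k-M^\T M)^{-1/2}$. This factor is unbounded and log-convex, and it is absent in the complex case.

Throughout, the cost of a sampler is measured in the real-number model. Unit cost is assigned to arithmetic, comparisons, square roots, exponentials, logarithms and draws of uniform or normal variates. The constant $\pi$ is available, and a spectral decomposition has cost polynomial in the dimension. A sampler is \emph{exact} if its output has precisely the stated distribution.

\section{The normalising constant}\label{sec:constant}

\subsection{Significance of the matrix-$t$ moments}

For a partition $\kappa$, let $C_\kappa$ be the zonal polynomial and let $(a)_\kappa=\prod_i\prod_{l=1}^{\kappa_i}\{a+l-1-(i-1)/2\}$. The confluent hypergeometric function is ${}_1F_1(a;c;A)=\sum_{j\ge0}F_j(a,c;A)$, where
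\begin{equation}\label{eq:terms}
F_j(a,c;A)=\frac1{j!}\sum_{\kappa}\frac{(a)_\kappa}{(c)_\kappa}C_\kappa(A)
\end{equation}
and the sum is over partitions of $j$ with at most $p$ parts.

Let $X\in\R^{p\times k}$ have independent standard normal entries and, independently, let $S\sim\mathrm W_k(\varsigma+k-1,I_k)$. Then $\Lambda=XS^{-1/2}$ has the matrix-$t$ distribution $\mathrm t_{p,k}(\varsigma,0,I_p,I_k)$ \citep[][Chapter 4]{GN00}. Its shared variation matrix is $\Delta=XS^{-1}X^\T$. Here $k$ may be any positive integer.

\begin{proposition}\label{prop:moments}
If $P$ is a uniform projection matrix of rank $k<p$, then
\begin{equation}\label{eq:projmom}
E[\{\tr(AP)\}^j]/j!=F_j(k/2,p/2;A).
\end{equation}
If $\varsigma=2r+2$ for an integer $r\ge j$, then for every $k\ge1$,
\begin{equation}\label{eq:tmom}
E[\{\tr(A\Delta)\}^j]/j!=(-1)^jF_j(k/2,-r;A).
\end{equation}
\end{proposition}

Both identities follow from classical properties of zonal polynomials. Their significance comes from comparing them: $P$ has the moments that $-\Delta$ would have at $\varsigma=2-p$. For example, the variance formula of \citet{HJ22} gives, for $i\ne l$,
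\[
\mathrm{Var}(\delta_{il})=\frac{k(k+\varsigma-2)}{(\varsigma-1)(\varsigma-2)(\varsigma-4)}.
\]
At $\varsigma=2-p$ this becomes $k(p-k)/\{p(p-1)(p+2)\}$, the variance of an off-diagonal entry of $P$. The advantage of $\Delta$ is that, given $S$, the entries of $X$ are independent and can be integrated out explicitly.

\subsection{A Pfaffian representation}

Fix $m\ge1$. Let $h_0,\ldots,h_m$ be the first Taylor coefficients of $u\mapsto\det(I_p-uA)^{-1/2}$. For integers $\alpha,\beta\ge0$, put
\[
J(\alpha,\beta)=\sum_{l=0}^{\beta}\frac{\beta!\,(\alpha+l)!}{l!\,2^{\alpha+l}}-\alpha!\,\beta!\,.
\]
For even $k$ and an integer $r\ge m$, let $Q(x)$ be the $k\times k$ matrix of polynomials with entries
\[
Q_{il}(x)=\sum_{u,v=0}^m h_uh_v\,x^{u+v}\,J(r+i-1-u,\;r+l-1-v).
\]

\begin{proposition}\label{prop:pfaffian}
We have $\det Q(0)>0$. For $0\le j\le m$, the moment~\eqref{eq:tmom} is the coefficient of $x^j$ in the power series $\{\det Q(x)/\det Q(0)\}^{1/2}$ with constant term $1$.
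\end{proposition}

The tool here is the integration formula of \citet{dB55}. Representations of hypergeometric functions by eigenvalue integrals, and of such integrals by Pfaffians, are familiar in random matrix theory \citep{Kan93,For10}. They were used by \citet{GR85} when the argument is a scalar matrix. What matters for our purposes is that Proposition~\ref{prop:pfaffian} involves only finite sums with rational coefficients. After clearing denominators, \eqref{eq:terms} is a polynomial in $(a,c)$ of moderate degree, and so it is determined by polynomially many matrix-$t$ moments.

\begin{theorem}\label{thm:constant}
There is a deterministic algorithm which, given $A$, $m$, $a$ and $c>(p-1)/2$, computes $F_0(a,c;A),\ldots,F_m(a,c;A)$ exactly, in a number of arithmetic operations polynomial in $p$ and $m$. For rational input, its bit complexity is polynomial in $m$ and the length of the input. Consequently, $Z(A)$ can be computed with relative error at most $2^{-L}$ at a cost polynomial in $p$, $\|A\|$ and $L$.
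\end{theorem}

The coefficient of $a^j$ in $F_j$ is the term of degree $j$ in ${}_0F_1(c;A)$. The same algorithm therefore computes that series, which normalises the matrix von Mises--Fisher distribution.

\section{Exact simulation}\label{sec:simulation}

\subsection{A sampler for large gaps}\label{subsec:gap}

Suppose that
\begin{equation}\label{eq:gap}
g(A)\ge d\log[\pi\{1+s(A)\}],
\end{equation}
and rotate so that $A$ is diagonal. Let $\gamma$ be the density under which the $M_{ji}$ are independent $\mathrm N\{0,1/(2w_{ji})\}$ variables. This is the natural normal approximation suggested by~\eqref{eq:quadratic}; see also \citet{YD25}. It cannot serve as an envelope on its own, since $f$ is unbounded, so we mix it with $f$.

Put $K=b\,\pi^{d/2}\prod w_{ji}^{-1/2}$. Propose $M$ from $(2\gamma+f)/3$, and reject it if $\|M\|\ge1$. Otherwise accept it with probability
\begin{equation}\label{eq:acc1}
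\frac{e^{-\EE\{P(M)\}}f(M)}{K\{2\gamma(M)+f(M)\}},
\end{equation}
and return $P(M)$. A draw from $f$ is given by the last $p-k$ rows of $X(X^\T X)^{-1/2}$.

\begin{proposition}\label{prop:gap}
Under~\eqref{eq:gap}, this is an exact rejection sampler for $\Bing_{p,k}(A)$, with acceptance probability at least $1/6$.
\end{proposition}

\subsection{A sampler for moderate spread}\label{subsec:local}

When~\eqref{eq:gap} fails, we create a gap by perturbing $A$ at random. The perturbation is the stochastic localisation process of \citet{Eld13}, used for sampling by \citet{EMS22}. Since $\|P\|_F^2=k$ for every projection of rank $k$, observing $P$ with normal noise leads to a conditional distribution that is again matrix Bingham. Theorem~\ref{thm:constant} then allows each step to be simulated without discretisation error, in the spirit of the reduction of sampling to counting \citep{JVV86}.

Give the symmetric matrices the inner product $\tr(AB)$. This space has dimension $D=p(p+1)/2$. Let $\phi_v$ be the centred normal density on it with covariance $v$ times the identity. Set $h=1/\{k(D+1)\}$ and
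\begin{equation}\label{eq:step}
q_A(W)=e^{-hk/2}\,\phi_h(W)\,Z(A+W)/Z(A).
\end{equation}
Start from $A_0=A-\lambda_pI_p$. While $A_j$ violates~\eqref{eq:gap}, draw $W_{j+1}$ from $q_{A_j}$ and put $A_{j+1}=A_j+W_{j+1}$. When $A_j$ first satisfies~\eqref{eq:gap}, return a draw from $\Bing_{p,k}(A_j)$ using Section~\ref{subsec:gap}.

The draw from~\eqref{eq:step} is made by rejection from $\phi_{h(1+1/D)}$. The normalising constants are refined only until the decision to accept or reject is determined, as in the series method \citep[][Chapter IV]{Dev86}.

\begin{proposition}\label{prop:local}
For every $A$, this sampler is exact for $\Bing_{p,k}(A)$. Its expected cost is bounded by a polynomial in $p$ and $s(A)$.
\end{proposition}

\subsection{Removing dominant eigenvalues}\label{subsec:peel}

It remains to replace the spread by its logarithm. If $\lambda_1$ is very large, the subspace nearly contains the leading eigenvector, and this direction can be split off. Fix upper bounds $p_0$ and $s_0$ for the dimension and the spread, and define
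\[
\ell=\log\{4p_0(1+s_0)\},\qquad R=8p_0^3\ell^2,\qquad \epsilon=\frac1{4p_0},\qquad \eta=\frac{\ell}{2R}.
\]
Suppose that $A$ is diagonal, $k\ge2$ and $\lambda_1-\lambda_{k+1}\ge R$. Let $A'=\diag(\lambda_2,\ldots,\lambda_p)$.

Draw $P'\sim\Bing_{p-1,k-1}\{(1-\eta)A'\}$ and put $\EE'=\lambda_2+\cdots+\lambda_k-\tr(A'P')$. Let $B$ be the compression of $(\lambda_1+\epsilon)I_{p-1}-A'$ to the $(p-k)$-dimensional space $\ker P'$. In that space, draw $z\sim\mathrm N\{0,(2B)^{-1}\}$. Reject the pair $(P',z)$ if $\|z\|\ge1$, and otherwise accept it with probability
\begin{equation}\label{eq:acc2}
e^{-\eta\EE'}\left\{\frac{\prod_{j>k}(\lambda_1+\epsilon-\lambda_j)}{\det B}\right\}^{1/2}
e^{-\epsilon(1-\|z\|^2)}(1-\|z\|^2)^{k/2-1}.
\end{equation}
On acceptance, return
\begin{equation}\label{eq:lift}
P=\bdiag(0,P')+vv^\T,\qquad v=\begin{pmatrix}(1-\|z\|^2)^{1/2}\\ z\end{pmatrix}.
\end{equation}

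\begin{proposition}\label{prop:peel}
If $p\le p_0$ and $s(A)\le s_0$, this is an exact rejection sampler for $\Bing_{p,k}(A)$, with acceptance probability at least $1-1/(2p_0)$.
\end{proposition}

The acceptance probability is close enough to one that the step can be applied recursively. Together, the three samplers cover every parameter matrix.

\begin{theorem}\label{thm:main}
There is an algorithm which, given any real symmetric $p\times p$ matrix $A$ and any $1\le k<p$, returns an exact draw from $\Bing_{p,k}(A)$. Its expected cost is at most $C[p\log\{2+s(A)\}]^C$, for an absolute constant $C$.
\end{theorem}

To simulate the frame $U$, take an orthonormal basis for the range of $P$ and post-multiply it by an independent uniform $k\times k$ orthogonal matrix.

\section{Applications}\label{sec:applications}

\subsection{Bayesian factor models}

\subsubsection{Model and prior}

Consider independent observations $y_i\sim\mathrm N_p(0,\Sigma+\Lambda\Lambda^\T)$, $i=1,\ldots,n$, where $\Sigma$ is known and positive definite. From the class of \citet{HJ22}, take the prior $\Lambda\sim\mathrm t_{p,k}(\varsigma,0,\Sigma,I_k)$ with $\varsigma$ a positive integer. After replacing $y_i$ by $\Sigma^{-1/2}y_i$, we may assume that $\Sigma=I_p$. Put
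\[
N_0=p+k+\varsigma-1,\qquad N=N_0+n,\qquad A=\bdiag\Bigl(\tfrac12\sum_iy_iy_i^\T,\,0\Bigr)\in\R^{N\times N}.
\]

\subsubsection{Analysis and results}

\begin{proposition}\label{prop:posterior}
Let $P\sim\Bing_{N,k}(A)$ and let $P_{11}$ be its leading $p\times p$ block. Then $(I_p-P_{11})^{-1}-I_p$ has the posterior distribution of $\Delta=\Lambda\Lambda^\T$. The Bayes factor for $k$ factors against none is $(b_{N_0,p}/b_{N,p})\,{}_1F_1(k/2;N/2;A)$.
\end{proposition}

By Theorem~\ref{thm:main}, independent posterior draws can be generated in expected polynomial time, for every data set and every number of factors. By Theorem~\ref{thm:constant}, the Bayes factors can be evaluated to $L$ bits at a cost polynomial in $N$, $\|A\|$ and $L$. Neither statement requires the factors to be strong or the model to be correct.

\subsection{Private principal components}

Let $x_1,\ldots,x_n$ lie in the unit ball of $\R^p$. Changing one record changes $\sum_i x_i^\T Px_i$ by at most one. Releasing a draw from $\Bing_{p,k}\{(\varepsilon/2)\sum_i x_ix_i^\T\}$ is therefore $\varepsilon$-differentially private \citep{MT07}. This is the mechanism of \citet{CSS13}, who implemented it with a Gibbs sampler. The privacy guarantee concerns the exact distribution, and need not hold for a chain stopped after finitely many iterations. Theorem~\ref{thm:main} implements the mechanism itself, for every rank, at an expected cost polynomial in $n$, $p$ and $\log(2+\varepsilon)$.

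\section{Discussion}

The real matrix Bingham distribution can be simulated exactly in expected polynomial time, although the log-concavity available in the complex case is lost. The main step was to replace a constrained frame by unconstrained matrix-$t$ loadings, whose shared variation matrix has computable moments, and then to interpolate in the degrees of freedom. The constant norm of a projection matrix allowed these moments to be turned into a sampler.

Some limitations should be stated. The polynomials in our bounds have high degree, and we have not implemented the algorithms. Rounding error in the sampler has not been analysed. The deterministic evaluation of $Z(A)$ is polynomial in $\|A\|$ rather than in its logarithm. Finally, for the more general density proportional to $\exp\{\tr(AOBO^\T)\}$ on orthogonal matrices $O$, Theorem~\ref{thm:main} applies when either $A$ or $B$ has only two distinct eigenvalues. The case of two arbitrary spectra is not settled here.

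\section*{Supplementary Materials}
\setcounter{subsection}{0}
\renewcommand{\thesubsection}{S\arabic{subsection}}

\subsection{Proof of Proposition~\ref{prop:chart}}

Let $U$ be a uniform frame, with upper $k\times k$ block $U_1$ and lower block $U_2$. Almost surely $U_1$ is invertible, with polar decomposition $U_1=(U_1U_1^\T)^{1/2}O$. Put $M=U_2O^\T$. Then $UO^\T=U(M)$, so $P(M)=UU^\T$ is uniform.

Let $H$ be a fixed orthogonal matrix. Replacing $U$ by $UH$ preserves its law, fixes $M$ and replaces $O$ by $OH$. Hence $O$ is uniform and independent of $M$. Replacing $U_1$ by $HU_1$ also preserves the law of $U$, and replaces $M$ by $MH^\T$. Thus $M$ has the same law as $MO=U_2$, which has density $f$ by~\eqref{eq:block}.

The diagonal entries of $P(M)$ are $1-\sum_jM_{ji}^2$ for $i\le k$ and $\sum_iM_{ji}^2$ for $j>k$. This gives~\eqref{eq:quadratic}.

The ratio $\Gamma_k(p/2)/\Gamma_k(k/2)$ is a product of $d$ terms of the form $\Gamma(x+1/2)/\Gamma(x)$ with $x\ge1/2$. By log-convexity of $\Gamma$, each is at least $\Gamma(1)/\Gamma(1/2)=\pi^{-1/2}$. Hence $b\ge\pi^{-d}$.

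Let $w=s(A)+d$, and let $I$ be the integral of $e^{-\EE}$ under the uniform distribution. We have $\EE\le w\|M\|_F^2$, and $f\ge b$ on $\|M\|_F<1$. Markov's inequality for a normal vector gives
\[
I\ge b\int_{\|M\|_F<1}e^{-w\|M\|_F^2}\,dM\ge b\,(\pi/w)^{d/2}\Bigl(1-\frac{d}{2w}\Bigr)\ge\tfrac12(\pi w)^{-d/2}.
\]
The Kullback--Leibler divergence of $\Bing_{p,k}(A)$ from the uniform distribution is $-E(\EE)-\log I$. It is non-negative, so $E(\EE)\le-\log I$, which gives the last claim. \qed

\subsection{Proof of Proposition~\ref{prop:moments}}

We use the following facts from \citet[][Section 7.2]{Mui82}, in which $\kappa$ is a partition of $j$. The polynomial $C_\kappa(Y)$ depends only on the non-zero eigenvalues of $Y$, and vanishes if $\kappa$ has more parts than the rank of $Y$. Further:
\begin{enumerate}
\item[(i)] $(\tr Y)^j=\sum_\kappa C_\kappa(Y)$;
\item[(ii)] $E\{C_\kappa(AHYH^\T)\}=C_\kappa(A)C_\kappa(Y)/C_\kappa(I_p)$ for a uniform $p\times p$ orthogonal matrix $H$;
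\item[(iii)] $C_\kappa(I_k)/C_\kappa(I_p)=(k/2)_\kappa/(p/2)_\kappa$ for $k\le p$;
\item[(iv)] $E\{C_\kappa(WY)\}=2^j(\nu/2)_\kappa C_\kappa(Y)$ for $W\sim\mathrm W_k(\nu,I_k)$;
\item[(v)] $E\{C_\kappa(W^{-1})\}=(-1/2)^jC_\kappa(I_k)/\bigl((k+1-\nu)/2\bigr)_\kappa$, provided that $\nu/2>\kappa_1+(k-1)/2$.
\end{enumerate}
By (i) and (ii), an orthogonally invariant random symmetric matrix $Y$ with finite $j$th moments satisfies
\begin{equation}\label{eq:invariant}
E[\{\tr(AY)\}^j]=\sum_\kappa C_\kappa(A)\,E\{C_\kappa(Y)\}/C_\kappa(I_p).
\end{equation}
Since $C_\kappa(P)=C_\kappa(I_k)$, fact (iii) gives~\eqref{eq:projmom}.

Adding zero rows and columns to $A$ changes neither side of~\eqref{eq:tmom}, so we may assume that $p\ge k$. Now $S$ has $\nu=2r+k+1$ degrees of freedom, and the condition in (v) holds because $r\ge j$. In particular, $E\{(\tr S^{-1})^j\}<\infty$ by (i), so $\Delta$ has finite $j$th moments. The non-zero eigenvalues of $\Delta$ are those of $X^\T XS^{-1}$, and $X^\T X\sim\mathrm W_k(p,I_k)$. Applying (iv), (v) and (iii) in turn,
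\[
E\{C_\kappa(\Delta)\}=2^j(p/2)_\kappa E\{C_\kappa(S^{-1})\}
=(-1)^j\frac{(p/2)_\kappa}{(-r)_\kappa}C_\kappa(I_k)
=(-1)^j\frac{(k/2)_\kappa}{(-r)_\kappa}C_\kappa(I_p).
\]
If $\kappa$ has more than $k$ parts, the first and last expressions both vanish. Substitution in~\eqref{eq:invariant} gives~\eqref{eq:tmom}. \qed

\subsection{Proof of Proposition~\ref{prop:pfaffian}}

The ordered eigenvalues $\omega_1<\cdots<\omega_k$ of $S/2$ have density proportional to
\[
\prod_{i<l}(\omega_l-\omega_i)\prod_l\omega_l^re^{-\omega_l}
\]
\citep[][Section 3.2]{Mui82}. Given $S$, the moment generating function of a normal quadratic form gives, for small $x$,
\[
E[\exp\{x\,\tr(A\Delta)\}\mid S]=\prod_{l=1}^k\det(I_p-xA/\omega_l)^{-1/2}.
\]
Let $H(u)=\sum_{j=0}^mh_ju^j$. For $j\le m$, the conditional moment $E[\{\tr(A\Delta)\}^j\mid S]/j!$ is therefore the coefficient of $x^j$ in the polynomial $\prod_lH(x/\omega_l)$. It remains to average this polynomial over $S$.

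For even $k$ and integrable functions $\psi_1,\ldots,\psi_k$ on $(0,\infty)$, the formula of \citet{dB55} states that
\[
\int_{\omega_1<\cdots<\omega_k}\det\{\psi_i(\omega_l)\}\,d\omega
=\Pf\Bigl\{\iint\sgn(t-\omega)\,\psi_i(\omega)\psi_l(t)\,d\omega\,dt\Bigr\}_{i,l=1}^k .
\]
Take $\psi_i(\omega)=\omega^{r+i-1}e^{-\omega}H(x/\omega)$, which is integrable since $r\ge m$. By the Vandermonde identity, the integrand on the left is the unnormalised eigenvalue density multiplied by $\prod_lH(x/\omega_l)$.

From $\int_\omega^\infty t^\beta e^{-t}dt=\beta!\,e^{-\omega}\sum_{l\le\beta}\omega^l/l!$, we obtain
\[
\iint\sgn(t-\omega)\,\omega^\alpha t^\beta e^{-\omega-t}\,d\omega\,dt=J(\alpha,\beta).
\]
The matrix on the right of de Bruijn's formula is thus $Q(x)$. It follows that $\Pf\,Q(0)>0$ and
\[
E\Bigl\{\prod_lH(x/\omega_l)\Bigr\}=\Pf\,Q(x)/\Pf\,Q(0).
\]
This polynomial has constant term $1$, and its square is $\det Q(x)/\det Q(0)$. \qed

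\subsection{Proof of Theorem~\ref{thm:constant}}

Define
\[
\Pi(c)=\prod_{i=1}^p\prod_{l=1}^m\{c+l-1-(i-1)/2\}.
\]
For $j\le m$, every denominator $(c)_\kappa$ in~\eqref{eq:terms} divides $\Pi(c)$. Hence $\Pi(c)F_j(a,c;A)$ is a polynomial of degree at most $m$ in $a$ and at most $pm$ in $c$. It is determined by its values on the grid
\[
a\in\{1,\ldots,m+1\},\qquad c\in\{-m,-m-1,\ldots,-m-pm\}.
\]
At each grid point, $\Pi(c)\ne0$, and Propositions~\ref{prop:moments} and~\ref{prop:pfaffian} apply with $k=2a$ and $r=-c$. Lagrange interpolation then gives the polynomial at any $(a,c)$. Finally, we divide by $\Pi(c)$, which is positive when $c>(p-1)/2$.

There are $(m+1)(pm+1)$ grid points, and at each of them $Q(x)$ has order at most $2m+2$. The polynomials $\det(I_p-uA)$ and $\det Q(x)$ have degrees at most $p$ and $2m(2m+2)$. They are found by evaluating determinants at integer points and interpolating. Their powers $-1/2$ and $1/2$, up to degree $m$, are obtained from the first $m+1$ terms of the binomial series. The arguments of $J$ are $O(pm)$. Each of this fixed number of stages takes polynomially many arithmetic operations. Each also takes polynomial time on rational input, which proves the first two claims.

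For the last claim, let $\rho=k^{1/2}\|A\|_F$, so that $|\tr(AP)|\le\rho$ and $Z(A)\ge e^{-\rho}$. By~\eqref{eq:projmom},
\[
\Bigl|Z(A)-\sum_{j=0}^mF_j(k/2,p/2;A)\Bigr|\le\sum_{j>m}\frac{\rho^j}{j!}\le2^{-m}e^{2\rho}\le2^{-m}e^{3\rho}Z(A).
\]
Since $e^3<2^5$, any $m\ge L+5\rho$ suffices. \qed

\subsection{Proof of Proposition~\ref{prop:gap}}

Write $g=g(A)$ and $s=s(A)$. By Proposition~\ref{prop:chart}, it is enough to simulate $M$ from the unnormalised density
\[
t(M)=e^{-\EE\{P(M)\}}f(M)=K\gamma(M)\det(I_k-M^\T M)^{-1/2},\qquad\|M\|<1 .
\]
We have $g\le w_{ji}\le s$. Together with $b\ge\pi^{-d}$ and~\eqref{eq:gap}, this gives $K\ge(\pi s)^{-d/2}\ge e^{-g/2}$.

If $\|M\|_F^2\le1/2$, then $\det(I_k-M^\T M)\ge1-\|M\|_F^2\ge1/2$, so $t\le2K\gamma$. Otherwise the shortfall is at least $g/2$, so $t\le e^{-g/2}f\le Kf$. Thus~\eqref{eq:acc1} is at most one and the sampler is exact.

The acceptance probability is $\int t/(3K)$. It is at least one third of the probability that $\|M\|_F<1$ under $\gamma$. By Markov's inequality, the latter is at least $1-d/(2g)$, which is at least $1/2$ since~\eqref{eq:gap} implies $g\ge d$. \qed

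\subsection{Proof of Proposition~\ref{prop:local}}

Write $s=s(A)$, so that $0\preceq A_0\preceq sI_p$.

\medskip\noindent\emph{Exactness.}
Let $P\sim\Bing_{p,k}(A_0)$. Given $P$, let $W_1,W_2,\ldots$ be independent with density
\[
\phi_h(W-hP)=\phi_h(W)\exp\{\tr(WP)-hk/2\},
\]
where we have used $\|P\|_F^2=k$. Put $A_j=A_0+W_1+\cdots+W_j$. By Bayes' theorem, the law of $P$ given $W_1,\ldots,W_j$ is $\Bing_{p,k}(A_j)$. The conditional density of $W_{j+1}$ is therefore $q_{A_j}$, and so this process has the same law as the one in the algorithm.

Let $\tau$ be the first $j$ at which~\eqref{eq:gap} holds. The event $\{\tau=j\}$ is determined by $W_1,\ldots,W_j$. Provided that $\tau$ is finite, a draw from $\Bing_{p,k}(A_\tau)$ thus has the marginal law of $P$.

\medskip\noindent\emph{Number of steps.}
With $t=jh$, we have $A_j=A_0+tP+t^{1/2}G$, where $G$ has density $\phi_1$. By Weyl's inequalities,
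\[
g(A_j)\ge t-s-2t^{1/2}\|G\|_F,\qquad s(A_j)\le t+s+2t^{1/2}\|G\|_F .
\]
Let $t_0=C_1(s+p^2\log p)$. For a large enough absolute constant $C_1$, every $t\ge t_0$ satisfies
\[
t\ge4s,\qquad t/2\ge d\log\{\pi(1+3t/2)\},\qquad 2^{D/2}\le e^{t/512}.
\]
For such $t$, the event $\|G\|_F^2\le t/64$ gives $g(A_j)\ge t/2$ and $s(A_j)\le3t/2$, and hence~\eqref{eq:gap}. Since $E\{\exp(\|G\|_F^2/4)\}=2^{D/2}$,
\begin{equation}\label{eq:tail}
\Pr(\tau>j)\le2^{D/2}e^{-t/256}\le e^{-jh/512}\qquad(jh\ge t_0).
\end{equation}
In particular, $\tau$ is almost surely finite.

\medskip\noindent\emph{Cost of one step.}
Let $h'=h(1+1/D)$, so that $1/h-1/h'=k$. As $|\tr(WP)|\le k^{1/2}\|W\|_F$, we have $Z(A_j+W)/Z(A_j)\le\exp(k^{1/2}\|W\|_F)$. Therefore
\[
\frac{q_{A_j}(W)}{\phi_{h'}(W)}\le(1+1/D)^{D/2}\exp\bigl(k^{1/2}\|W\|_F-k\|W\|_F^2/2\bigr)\le e .
\]
We propose $W$ from $\phi_{h'}$, draw $u$ uniformly on $(0,1)$, and accept if $u<\alpha=q_{A_j}(W)/\{e\,\phi_{h'}(W)\}$. The expected number of proposals is $e$.

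To decide whether $u<\alpha$, take $L=1,2,\ldots$ in turn. Use Theorem~\ref{thm:constant} to compute $Z(A_j)$ and $Z(A_j+W)$ with relative error at most $2^{-L}$. Since $\alpha\le1$, the resulting value $\alpha_L$ satisfies $|\alpha_L-\alpha|\le2^{2-L}$. Stop as soon as $|u-\alpha_L|>2^{2-L}$, at which point the sign of $u-\alpha$ is known.

Continuing beyond level $L$ requires $|u-\alpha|\le2^{3-L}$, which has probability at most $2^{4-L}$. The expected cost of the decision is thus polynomial in $p$, $\|A_j\|_F$ and $\|W\|_F$. Because $h'D\le1$, each moment of $\|W\|_F$ under $\phi_{h'}$ is bounded by a constant depending only on its order. By Wald's identity, the expected cost of a step given $A_j$, including the check of~\eqref{eq:gap}, is at most $C_2(p+\|A_j\|_F)^{C_2}$ for an absolute constant $C_2$.

\medskip\noindent\emph{Total cost.}
By the Cauchy--Schwarz inequality, the expected cost of all the steps is at most
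\[
C_2\sum_{j\ge0}\Pr(\tau>j)^{1/2}\bigl[E\{(p+\|A_j\|_F)^{2C_2}\}\bigr]^{1/2}.
\]
From $A_j=A_0+tP+t^{1/2}G$, the moment is bounded by a polynomial in $p$, $s$ and $jh$. Both $t_0$ and $1/h$ are polynomially bounded, so~\eqref{eq:tail} bounds the sum by a polynomial in $p$ and $s$. The final draw has polynomial expected cost by Proposition~\ref{prop:gap}. \qed

\subsection{Proof of Proposition~\ref{prop:peel}}

\noindent\emph{The target in the new coordinates.}
Let $e_1$ be the first coordinate vector. Almost every $P$ has a unique representation~\eqref{eq:lift} with $z\in\ker P'$ and $0<\|z\|<1$. Indeed, $v=Pe_1/\|Pe_1\|$, and $P'$ projects onto the intersection of the range of $P$ with $e_1^\perp$.

Suppose that $P$ is uniform. Then $\|z\|^2=1-e_1^\T Pe_1$ has the $\mathrm{Beta}\{(p-k)/2,k/2\}$ distribution. Orthogonal transformations fixing $e_1$ preserve the law of $P$ and act transitively on the pairs $(P',z/\|z\|)$. Hence $P'$ is uniform and, given $P'$, the vector $z$ has density proportional to $(1-\|z\|^2)^{k/2-1}$ on the unit ball of $\ker P'$.

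Direct substitution gives $\EE(P)=\EE'+z^\T Bz-\epsilon\|z\|^2$. The target density for $(P',z)$ is therefore proportional to
\[
\exp(-\EE'-z^\T Bz+\epsilon\|z\|^2)\,(1-\|z\|^2)^{k/2-1},\qquad\|z\|<1.
\]
The proposal density is proportional to $\exp\{-(1-\eta)\EE'-z^\T Bz\}(\det B)^{1/2}$. The ratio of target to proposal is proportional to~\eqref{eq:acc2}, so exactness follows once~\eqref{eq:acc2} is shown to be at most one.

\medskip\noindent\emph{Validity of the acceptance probability.}
For $j>k$, let $\beta_j=\lambda_1+\epsilon-\lambda_j$, so that $R+\epsilon\le\beta_j\le s_0+1$. By Cauchy interlacing, the eigenvalues of $B$ can be written as $\beta_j-\delta_j$ with $0\le\delta_j\le\beta_j-\epsilon$. Taking traces gives $\sum_j\delta_j=\EE'$.

The function $\delta\mapsto\log\{\beta_j/(\beta_j-\delta)\}$ is convex and vanishes at zero. On $[0,\beta_j-\epsilon]$ it lies below its chord, so
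\[
0\le\log\frac{\beta_j}{\beta_j-\delta_j}\le\delta_j\,\frac{\log(\beta_j/\epsilon)}{\beta_j-\epsilon}\le\frac{\delta_j\ell}{R}=2\eta\delta_j .
\]
The second factor in~\eqref{eq:acc2} therefore lies between $1$ and $e^{\eta\EE'}$. The last two factors are at most one, since $k\ge2$. Thus~\eqref{eq:acc2} is at most one.

\medskip\noindent\emph{Probability of rejection.}
Using the lower bound $1$ for the second factor, the probability of rejecting a given pair is at most
\[
\eta\EE'+\epsilon+\min(1,k\|z\|^2).
\]
Apply the last part of Proposition~\ref{prop:chart} to $(1-\eta)A'$. Its spread is at most $s_0$, and the corresponding value of $d$ is at most $p_0^2/4$. Since $\pi(s_0+p_0^2/4)\le e^{2\ell}$ and $\ell\ge2$,
\[
(1-\eta)E(\EE')\le p_0^2\ell/4+\log2\le p_0^2\ell/2 .
\]
As $\eta\le1/2$, it follows that $E(\EE')\le p_0^2\ell$, and so $\Pr(\EE'>R/2)\le2p_0^2\ell/R$.

When $\EE'\le R/2$, every eigenvalue of $B$ is at least $R/2$. In that case $E(k\|z\|^2\mid P')\le k(p-k)/R\le p_0^2/(4R)$. Altogether, the probability of rejection is at most
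\[
\frac1{4p_0}+\frac{p_0^2}{R}\Bigl(\frac{\ell^2}2+2\ell+\frac14\Bigr)\le\frac1{4p_0}+\frac{2p_0^2\ell^2}{R}=\frac1{2p_0}.
\]
This completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Let $p_0$ and $s_0$ be the dimension and spread of the input, and keep $\ell$, $R$, $\epsilon$ and $\eta$ fixed throughout. Consider a problem with $1\le k<p\le p_0$ and $s(A)\le s_0$.

If both $\lambda_1-\lambda_{k+1}<R$ and $\lambda_k-\lambda_p<R$, then $s(A)<2R$ and we use Proposition~\ref{prop:local}.

Otherwise, note that $P\sim\Bing_{p,k}(A)$ if and only if $I_p-P\sim\Bing_{p,p-k}(-A)$. This correspondence interchanges the two differences above, so we may assume that $\lambda_1-\lambda_{k+1}\ge R$. If $k=1$, then $g(A)\ge R\ge d\ell$, so~\eqref{eq:gap} holds and we use Proposition~\ref{prop:gap}. If $k\ge2$, we use Proposition~\ref{prop:peel} and generate each proposal $P'$ recursively. The recursive problem has dimension $p-1$, rank $1\le k-1<p-1$ and spread at most $s_0$. By induction on $p$, the output is exact.

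Let $T$ bound the expected cost of either non-recursive case, and also the work in one proposal outside its recursive call. By Propositions~\ref{prop:gap} and~\ref{prop:local}, we can take $T$ to be polynomial in $p_0$ and $R$. Let $T_p$ be the largest expected cost in dimension $p$, with $T_1=0$. Wald's identity gives
\[
T_p\le\{1-1/(2p_0)\}^{-1}(T_{p-1}+T).
\]
Since $\{1-1/(2p_0)\}^{p_0}\ge1/2$, we obtain $T_{p_0}\le2p_0T$. Finally, $R=8p_0^3[\log\{4p_0(1+s_0)\}]^2$, which gives the stated bound. \qed

\subsection{Proof of Proposition~\ref{prop:posterior}}

Under the prior, $\Delta=XS^{-1}X^\T$. We can write $S=X_2^\T X_2$, where $X_2$ is an independent $(\varsigma+k-1)\times k$ standard normal matrix. By the Woodbury identity,
\[
I_p-(I_p+\Delta)^{-1}=X(X^\T X+X_2^\T X_2)^{-1}X^\T=MM^\T,
\]
where $M=X(X^\T X+X_2^\T X_2)^{-1/2}$. This matrix consists of the first $p$ rows of a uniform $N_0\times k$ frame, so it has density $f_{N_0,p}$.

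Relative to the model with $\Delta=0$, the likelihood is
\[
\det(I_k-M^\T M)^{n/2}\exp\Bigl(\tfrac12\sum_iy_i^\T MM^\T y_i\Bigr).
\]
By~\eqref{eq:block}, its product with the prior density is
\[
\frac{b_{N_0,p}}{b_{N,p}}\,f_{N,p}(M)\exp\Bigl(\tfrac12\sum_iy_i^\T MM^\T y_i\Bigr).
\]
Under $f_{N,p}$, the matrix $MM^\T$ is the leading block of a uniform $N\times N$ projection matrix $P$ of rank $k$, and the exponent equals $\tr(AP)$. Normalising gives the posterior. Integrating, and using~\eqref{eq:projmom}, gives the Bayes factor. \qed

\begin{thebibliography}{99}
\small

\bibitem[Bingham(1974)]{Bin74} Bingham, C. (1974). An antipodally symmetric distribution on the sphere. \emph{Ann. Statist.} 2, 1201--1225.

\bibitem[Butler and Wood(2002)]{BW02} Butler, R. W. and Wood, A. T. A. (2002). Laplace approximations for hypergeometric functions with matrix argument. \emph{Ann. Statist.} 30, 1155--1177.

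\bibitem[Chaudhuri et al.(2013)]{CSS13} Chaudhuri, K., Sarwate, A. D. and Sinha, K. (2013). A near-optimal algorithm for differentially-private principal components. \emph{J. Mach. Learn. Res.} 14, 2905--2943.

\bibitem[Chikuse(2003)]{Chi03} Chikuse, Y. (2003). \emph{Statistics on Special Manifolds}. Springer.

\bibitem[de Bruijn(1955)]{dB55} de Bruijn, N. G. (1955). On some multiple integrals involving determinants. \emph{J. Indian Math. Soc.} 19, 133--151.

\bibitem[Devroye(1986)]{Dev86} Devroye, L. (1986). \emph{Non-Uniform Random Variate Generation}. Springer.

\bibitem[Eaton(1989)]{Eat89} Eaton, M. L. (1989). \emph{Group Invariance Applications in Statistics}. Institute of Mathematical Statistics.

\bibitem[El Alaoui et al.(2022)]{EMS22} El Alaoui, A., Montanari, A. and Sellke, M. (2022). Sampling from the Sherrington--Kirkpatrick Gibbs measure via algorithmic stochastic localization. In \emph{Proc. 63rd IEEE Symposium on Foundations of Computer Science}.

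\bibitem[Eldan(2013)]{Eld13} Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 532--569.

\bibitem[Forrester(2010)]{For10} Forrester, P. J. (2010). \emph{Log-Gases and Random Matrices}. Princeton University Press.

\bibitem[Ge et al.(2021)]{GLLR21} Ge, R., Lee, H., Lu, J. and Risteski, A. (2021). Efficient sampling from the Bingham distribution. In \emph{Proc. 32nd International Conference on Algorithmic Learning Theory}.

\bibitem[Gupta and Nagar(2000)]{GN00} Gupta, A. K. and Nagar, D. K. (2000). \emph{Matrix Variate Distributions}. Chapman \& Hall/CRC.

\bibitem[Gupta and Richards(1985)]{GR85} Gupta, R. D. and Richards, D. St. P. (1985). Hypergeometric functions of scalar matrix argument are expressible in terms of classical hypergeometric functions. \emph{SIAM J. Math. Anal.} 16, 852--858.

\bibitem[Hashiguchi et al.(2013)]{HNTT13} Hashiguchi, H., Numata, Y., Takayama, N. and Takemura, A. (2013). The holonomic gradient method for the distribution function of the largest root of a Wishart matrix. \emph{J. Multivariate Anal.} 117, 296--312.

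\bibitem[Heaps and Jermyn(2022)]{HJ22} Heaps, S. E. and Jermyn, I. H. (2022). Structured prior distributions for the covariance matrix in latent factor models. arXiv:2208.07831.

\bibitem[Hoff(2009)]{Hof09} Hoff, P. D. (2009). Simulation of the matrix Bingham--von Mises--Fisher distribution, with applications to multivariate and relational data. \emph{J. Comput. Graph. Statist.} 18, 438--456.

\bibitem[Jauch et al.(2021)]{JHD21} Jauch, M., Hoff, P. D. and Dunson, D. B. (2021). Monte Carlo simulation on the Stiefel manifold via polar expansion. \emph{J. Comput. Graph. Statist.} 30, 622--631.

\bibitem[Jerrum et al.(1986)]{JVV86} Jerrum, M. R., Valiant, L. G. and Vazirani, V. V. (1986). Random generation of combinatorial structures from a uniform distribution. \emph{Theoret. Comput. Sci.} 43, 169--188.

\bibitem[Kaneko(1993)]{Kan93} Kaneko, J. (1993). Selberg integrals and hypergeometric functions associated with Jack polynomials. \emph{SIAM J. Math. Anal.} 24, 1086--1110.

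\bibitem[Kapralov and Talwar(2013)]{KT13} Kapralov, M. and Talwar, K. (2013). On differentially private low rank approximation. In \emph{Proc. 24th ACM--SIAM Symposium on Discrete Algorithms}.

\bibitem[Kent et al.(2018)]{KGM18} Kent, J. T., Ganeiber, A. M. and Mardia, K. V. (2018). A new unified approach for the simulation of a wide class of directional distributions. \emph{J. Comput. Graph. Statist.} 27, 291--301.

\bibitem[Khatri and Mardia(1977)]{KM77} Khatri, C. G. and Mardia, K. V. (1977). The von Mises--Fisher matrix distribution in orientation statistics. \emph{J. R. Stat. Soc. B} 39, 95--106.

\bibitem[Koev and Edelman(2006)]{KE06} Koev, P. and Edelman, A. (2006). The efficient evaluation of the hypergeometric function of a matrix argument. \emph{Math. Comp.} 75, 833--846.

\bibitem[Kume et al.(2013)]{KPW13} Kume, A., Preston, S. P. and Wood, A. T. A. (2013). Saddlepoint approximations for the normalizing constant of Fisher--Bingham distributions on products of spheres and Stiefel manifolds. \emph{Biometrika} 100, 971--984.

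\bibitem[Leake et al.(2021)]{LMV21} Leake, J., McSwiggen, C. and Vishnoi, N. K. (2021). Sampling matrices from Harish-Chandra--Itzykson--Zuber densities with applications to quantum inference and differential privacy. In \emph{Proc. 53rd ACM Symposium on Theory of Computing}.

\bibitem[McSherry and Talwar(2007)]{MT07} McSherry, F. and Talwar, K. (2007). Mechanism design via differential privacy. In \emph{Proc. 48th IEEE Symposium on Foundations of Computer Science}.

\bibitem[Muirhead(1982)]{Mui82} Muirhead, R. J. (1982). \emph{Aspects of Multivariate Statistical Theory}. Wiley.

\bibitem[Yun and Dudeja(2025)]{YD25} Yun, Y. and Dudeja, R. (2025). High-dimensional asymptotics of differentially private PCA. Preprint.

\end{thebibliography}

\end{document}
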